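# The Hawking–Reall bound is the exact threshold for mode stability of Kerr–AdS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subextremal Kerr–anti-de Sitter black hole is mode stable under gravitational perturbations if and only if it satisfies the Hawking–Reall bound. Beyond the bound we construct exponentially growing solutions of the linearised Einstein equations that fix the conformal boundary, and we compute their growth rates. We also obtain growing Klein–Gordon modes for every mass above the Breitenlohner–Freedman bound.

## 1. Introduction

Set the AdS radius to 1. For $0\le a<1$ and $M>0$ put
$$\Xi=1-a^2,\quad b=1+a^2,\quad p=a\cos\theta,\quad \Sigma=r^2+p^2,\quad \Delta=(r^2+a^2)(1+r^2)-2Mr .$$
The Kerr–AdS metric is
$$g=-\frac{\Delta}{\Sigma}\Big(dt-\frac{a\sin^2\theta}{\Xi}d\phi\Big)^2+\frac{\Sigma\, dr^2}{\Delta}+\frac{\Sigma\, d\theta^2}{1-p^2}+\frac{(1-p^2)\sin^2\theta}{\Sigma}\Big(a\,dt-\frac{r^2+a^2}{\Xi}d\phi\Big)^2 .$$
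We assume it is subextremal: $\Delta$ has a simple largest root $r_+>0$. The *Hawking–Reall bound* [1] is $a\le r_+^2$.

Gravitational perturbations are governed by the spin $\pm2$ Teukolsky equations, coupled at infinity by the requirement that the conformal boundary metric be fixed [2]. A *mode* is a nonzero solution with time dependence $e^{-i\omega t}$ that is regular at the future horizon (see §2). *Mode stability* means that there is no mode with $\operatorname{Im}\omega\ge0$.

### Previous results

- Graf and Holzegel [2] proved mode stability when the bound holds and, in addition, $a\le 1/20$ or $a\le r_+^2/4$. They expected these extra hypotheses to be unnecessary and the bound to be sharp.
- Graf [3] constructed non-growing stationary modes for parameters accumulating at $a=r_+^2$. For $a<r_+^2$ he excluded stationary modes of large azimuthal number.
- Green, Hollands, Ishibashi and Wald [4] showed that for $a>r_+^2$ some perturbations have negative canonical energy and cannot settle down. This does not give growth. Growing gravitational modes were known only heuristically and numerically [5, 6].
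- For the Klein–Gordon equation, Dold [7], following Shlapentokh-Rothman [8], found growing modes for each mass on certain spacetimes, and on each spacetime with $a>r_+^2$ for certain masses. He left the general case open.

### New results

**Theorem 1.** *A subextremal Kerr–AdS spacetime is mode stable if and only if $a\le r_+^2$.*

The unstable half follows from a more precise statement. Put
$$A(x)=1+bx^2-2Mx^3+a^2x^4,\qquad x_0=\frac{(1+a)^2}{2M},\qquad I=\int_0^{x_0}\frac{x\sqrt{1-x/x_0}}{A(x)}\,dx .$$

**Theorem 2.** *Let $a>0$ and $a\ne r_+^2$, and fix integers $j,n\ge0$. For every sufficiently large azimuthal number $m$ there is a mode with $\operatorname{Re}\omega=(1-a)m+j+n+1+o(1)$ and*
$$\operatorname{Im}\omega=\operatorname{sgn}(a-r_+^2)\,\exp\big(-2\Xi I m+o(m)\big).\tag{1}$$
*There is also a solution $h$ of the linearised Einstein equations, with dependence $e^{-i\omega t+im\phi}$, such that:*

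- *$h$ is smooth up to the future horizon;*
- *$r^{-2}h$ is smooth up to the conformal boundary, and its pullback to the boundary vanishes;*
- *neither $h$ nor $\operatorname{Re}h$ is pure gauge.*

**Theorem 3.** *Let $a,j,n$ be as in Theorem 2, and let $\kappa>-1$. For all large $m$, the equation $\Box_g\Psi+(\frac94-\kappa^2)\Psi=0$ has a mode solution with radial behaviour $r^{-3/2-\kappa}(1+O(r^{-2}))$ at infinity. Its frequency satisfies (1) and $\operatorname{Re}\omega=(1-a)m+j+2n+\frac32+\kappa+o(1)$.*

Here $\kappa>0$ is the Dirichlet condition and $-1<\kappa<0$ is the Neumann condition. We make no claim about extremal black holes or nonlinear dynamics.

### Method

Herbst and Rama [9] study resonances in a weak electric field $f$. The far field returns outgoing waves, so the resonance condition says that a round-trip factor, containing $e^{4iz^{3/2}/3f}$, equals one. The modulus of this factor changes rapidly off the real axis, which pins the resonances to the axis. Self-adjointness keeps them below it.

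We use this mechanism with $1/m$ in place of $f$. The modes are again pinned to the real axis, and an exact flux identity decides on which side they lie. The physical picture is the black hole bomb of Press and Teukolsky [10].

Several other ideas are borrowed. The well near infinity was analysed for Schwarzschild–AdS scalars in [11, 12]. Teukolsky–Starobinsky conservation laws, and a deformation to $a=0$, appear in [2]. The splitting into two Robin conditions and the use of both radiation gauges are due to Dias and Santos [13].

Beyond the Teukolsky equations and textbook analysis, we rely on two published results.

**(A)** [2] For all subextremal parameters, a mode with real $\omega$ and azimuthal number $m$ has $\omega=m\omega_+$, where $\omega_+=\Xi a/(r_+^2+a^2)$. For $a=0$, mode stability holds.

**(B)** The Hertz map produces solutions of the linearised Einstein equations [14; 13, §2.4]. It is stated explicitly in §5.

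## 2. The separated equations

Let $x=1/r$ and $x_+=1/r_+$. Then $A=x^4\Delta$ is positive on $[0,x_+)$ and $A'(x_+)<0$. Define
$$\sigma=a^2\omega-\Xi am,\quad k=\omega+\sigma x^2,\quad H=\omega p^2-\sigma,$$
$$J=6a^2x^2-6Mx,\quad Q=(a^2-p^2)(1-p^2).$$
Note that $k(x_+)=(1+a^2x_+^2)(\omega-m\omega_+)$.

In the notation of [2], whose time coordinate is $\Xi t$, write $\widetilde\alpha^{[+2]}$ and the complex conjugate of $\widetilde\alpha^{[-2]}$ as $e^{-i\omega t+im\phi}(1+a^2x^2)^{-3/2}v_\pm(x)S(-p)$. The Teukolsky system becomes
$$\mathsf LS:=-(QS')'+\Big[\frac{(H+Q')^2}{Q}-8\omega p-Q''-6p^2\Big]S=\lambda S,\tag{2}$$
$$Av_\pm''-A'v_\pm'+\Big[\frac{k^2\pm2ikA'}{A}\mp4ik'+J-\lambda\Big]v_\pm=0,\tag{3}$$
$$v_+(0)=v_-(0),\qquad v_+'(0)=-v_-'(0).\tag{4}$$
For $a=0$, read (2) in the variable $\cos\theta$.

Regularity on the axis means that near $p=\pm a$ the function $S$ is $(a\mp p)^{|m\mp2|/2}$ times an analytic function. This selects the Friedrichs realisation of $\mathsf L$. We have $\mathsf L=\mathsf L_0+\omega\mathsf L_1+\omega^2\mathsf L_2$, where $\mathsf L_0$ is self-adjoint, $\mathsf L_1$ is a real function of size $O(1+|m|)$, and
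$$\mathsf L_2=\frac{a^2-p^2}{1-p^2}\in[0,a^2].$$

Separated modes suffice. Indeed, $\mathsf L_0$ has trace class resolvent, so the root vectors of $\mathsf L^*$ are complete by Keldysh's theorem [15, Ch. V]. Any mode therefore has a nonzero Riesz projection for some $m$ and $\lambda$. Applying a suitable power of $\mathsf L-\lambda$ to it gives a separated mode.

Let $E=\exp(i\int_0^xk/A)$. Regularity at the future horizon means that $v_+=Ef$ and $v_-=EA^2u$, with $f$ and $u$ smooth at $x_+$. They are then holomorphic near $[0,x_+]$. Equations (3) become
$$Af''-(A'-2ik)f'+(J-3ik'-\lambda)f=0,\tag{5}$$
$$Au''+(3A'+2ik)u'+(2A''+5ik'+J-\lambda)u=0.\tag{6}$$
Since $J=\frac12A''-b$, differentiating (5) four times gives (6) for $u=f''''$. This is the Teukolsky–Starobinsky identity. For $v=Ef$ we write $\tilde v=EA^2f''''$.

## 3. Three lemmas

The first lemma is the pinning mechanism.

**Lemma 4.** *Let $\rho_m$ be holomorphic on a disc centred at $z_0\in\mathbb R$. Suppose $\rho_m\to e^{i\psi}$ uniformly, where $\psi$ is holomorphic, $\psi(z_0)=0$ and $\psi'(z_0)>0$. Then for large $m$ there are points $z_m\to z_0$ with $\rho_m(z_m)=1$ and*
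$$\operatorname{Im}z_m=\frac{\log|\rho_m(\operatorname{Re}z_m)|}{\psi'(z_0)+o(1)} .$$

*Proof.* On a smaller disc, $\rho_m=e^{i\psi_m}$ with $\psi_m\to\psi$. Hurwitz's theorem gives zeros $z_m\to z_0$ of $\psi_m$. Now take imaginary parts in
$$0=\psi_m(\operatorname{Re}z_m)+i\,(\psi'(z_0)+o(1))\operatorname{Im}z_m.\qquad\square$$

**Lemma 5.** *Let $\gamma:(-\infty,0]\to\mathbb C$ be a piecewise regular path that avoids the zeros of $A$ and tends to $x_+$ at $-\infty$. Let $q$ be holomorphic and nonzero near its closure. Suppose that, for some $0<\varepsilon\le c\le\frac12$,*
$$\operatorname{Re}(q\dot\gamma/A)\le-c\,|q\dot\gamma/A|.\tag{7}$$
*Let $W$ be a meromorphic solution of $AW'=N^2q^2-W^2+\mathcal R_1W+\mathcal R_0$, where $N>0$ and*
$$2N|\mathcal R_1q-Aq'|+|\mathcal R_0|<c\varepsilon N^2|q|^2\quad\text{on }\gamma .$$
*If $|W/(Nq)+1|<\varepsilon$ at $x_+$, then the same holds along $\gamma$.*

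*Proof.* Write $W=-Nq(1+\eta)$. Then
$$A\eta'=Nq(2\eta+\eta^2)+(\mathcal R_1-Aq'/q)(1+\eta)-\mathcal R_0/(Nq).$$
Wherever $|\eta|=\varepsilon$, the derivative of $|\eta|$ along $\gamma$ is strictly less than $N|q\dot\gamma/A|(-2c\varepsilon+\varepsilon^2+c\varepsilon)\le0$. So $|\eta|$ never reaches $\varepsilon$. $\square$

Next we factorise the boundary condition. With $\tilde\lambda=\lambda+2b$, put
$$P=\lambda\tilde\lambda-4\omega^2\lambda+12\omega\sigma-12a^2,\qquad B=8\omega^3-4\omega\tilde\lambda+8\sigma,\qquad R=12\sigma\lambda-2\omega\lambda^2,$$
$$G=P+\omega B,\qquad T=R-2\omega P-\omega^2B .$$
Set $\mathcal K=G^2+BT=P^2+BR$. Expanding gives
$$\mathcal K=(\lambda\tilde\lambda+12\omega\sigma-12a^2)^2+96\lambda(a^2\omega^2+\sigma^2)-16\omega\sigma\lambda(\lambda+3\tilde\lambda).\tag{8}$$

**Lemma 6.** *Let $s^2=\mathcal K\ne0$ and $G+s\neq0$. Let $v=Ef$, where $f$ solves (5) and is smooth at $x_+$. Define*
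$$X=v(0)+\frac{iB}{G+s}v'(0),\qquad Y=\Big(1+\frac{12iM\omega}{s}\Big)\Big(v'(0)+\frac{iT}{G+s}v(0)\Big).$$
*Then*
$$(1+12iM\omega/s)\,(v\tilde v)'(0)=(G+s)XY.\tag{9}$$
*If $\omega,\lambda,s$ are real, then also*
$$i(G+s)\operatorname{Im}(\bar XY)=2(A'+ik)\bar ff''''\big|_{x=x_+}.\tag{10}$$

*Proof.* By (5), the numbers $f_l=f^{(l)}(0)$ satisfy
$$\begin{aligned}
f_2&=-2i\omega f_1+\lambda f_0,\\
f_3&=-2i\omega f_2+\tilde\lambda f_1+6(M+i\sigma)f_0,\\
f_4&=-2i\omega f_3+\tilde\lambda f_2+8i\sigma f_1-12a^2f_0,\\
f_5&=-2i\omega f_4+\lambda f_3-6(M-i\sigma)f_2-12a^2f_1 .
\end{aligned}$$
Hence
$$f_4=(P-12iM\omega)f_0+iBf_1,\qquad f_5+2i\omega f_4=iRf_0+(P+12iM\omega)f_1.\tag{11}$$
At $x=0$ we have $(v,v')=(f_0,f_1+i\omega f_0)$ and $(\tilde v,\tilde v')=(f_4,f_5+i\omega f_4)$. Therefore
$$(v\tilde v)'=iTv^2+2Gvv'+iBv'^2\quad\text{at }x=0.$$
Since $BT=s^2-G^2$, this factorises as in (9).

For real parameters, $\bar v$ and $\tilde v$ both solve the equation for $v_-$. So $A^{-1}(\bar v\tilde v'-\bar v'\tilde v)$ is constant. At $x_+$ it equals the right side of (10). At $0$, by (11), it equals
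$$i\big[T|v|^2-B|v'|^2+2\operatorname{Im}\big((G+12iM\omega)\bar vv'\big)\big].$$
Expanding the left side of (10) with $BT=s^2-G^2$ gives the same expression. $\square$

## 4. Construction of the modes

Put $\mu=(1-a)m$, $N=\Xi m=(1+a)\mu$ and $\omega=\mu+z$. Here $z$ ranges over a small disc about $z_0=j+n+1$, with radius independent of $m$.

### Step 1: the angular eigenvalue

We have $H=\mu(a+p^2)-z(a^2-p^2)$ and $(a+p^2)^2=Q+(1+a)^2p^2$. So the potential in (2) is
$$\mu^2-2a\mu z+\frac{N^2p^2+O(N|p|+1)}{Q}.$$
Take $z$ real, $\delta$ small and $N$ large. For $|p|\ge\delta$ the last term is at least $c_\delta N^2$. For $|p|\le\delta$ it equals $(1+O(\delta))N^2p^2/a^2+O_\delta(1)$, and $Q=a^2(1+O(\delta))$.

The oscillator $-a^2\partial_p^2+N^2p^2/a^2$ has eigenvalues $(2j+1)N$. By Dirichlet–Neumann bracketing at $\pm\delta$, the $j$-th eigenvalue of $\mathsf L$ is therefore
$$\lambda(z)=\mu^2-2a\mu z+(2j+1)N+o(N).\tag{12}$$
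The neighbouring gaps have size comparable to $N$, and $\|\partial_z\mathsf L\|=O(N)$. By analytic perturbation theory, $\lambda(z)$ is holomorphic on a fixed disc, with $(\lambda-\mu^2)/N$ bounded. By Vitali's theorem, (12) holds uniformly on a smaller disc.

### Step 2: from the horizon to the well

Now $k=\mu(1-ax^2)+z(1+a^2x^2)$. Thus $\operatorname{Re}k(x_+)$ has size comparable to $N$ and has the sign of $r_+^2-a$. It follows that (5) has a unique solution that is holomorphic at $x_+$ with $f(x_+)=1$. This solution is holomorphic in $z$.

Differentiating (5) $l$ times at $x_+$ gives
$$((l-1)A'+2ik)f^{(l+1)}=\lambda f^{(l)}+O(N)\sum_{l'\le l}|f^{(l')}| .$$
By induction,
$$f^{(l)}(x_+)=\Big(\frac{\lambda}{2ik(x_+)}\Big)^l(1+O(N^{-1})),\qquad l\le4.\tag{13}$$

Let $v=Ef$, $W=Av'/v$ and $q^2=x^2(1-x/x_0)$. Then
$$\mu^2\big(A-(1-ax^2)^2\big)=N^2q^2 .$$
In particular $q^2(x_+)<0$, so $x_0<x_+$. By (3) and (12),
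$$AW'=N^2q^2-W^2+2A'W+\mathcal R_0,\qquad \mathcal R_0=N\big(2j+1-2z+o(1)+O(|x|)\big).\tag{14}$$

Suppose $a>r_+^2$. (For $a<r_+^2$, reflect the following construction in the real axis.) Take $q>0$ on $(0,x_0)$ and continue it below $x_0$. Then $q=i|q|$ on $(x_0,x_+]$, and
$$W(x_+)=ik(x_+)=-Nq(x_+)+O(1).$$

We construct a path $\gamma$ satisfying (7) inside a thin neighbourhood of $[0,x_+]$ on which $f$ is holomorphic. The function $\xi(x)=\int_x^{x_0}q/A$ maps the lower half of a small neighbourhood of $x_0$ bijectively onto a sector $\{0\le\arg\xi\le3\pi/2,\ |\xi|<2\delta\}$.

Consider the flow $\dot x=-ie^{-i\beta}A/q$. For $\beta=0$, the point $x_+$ is a hyperbolic source and $(x_0,x_+)$ is an orbit leaving it. By continuity, we can choose $x_1$ slightly below the real axis, with $\arg\xi(x_1)$ just under $3\pi/2$, and a small $\beta>0$, so that the backward orbit of $x_1$ tends to $x_+$. The path has three pieces:

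1. this orbit, from $x_+$ to $x_1$, on which $\operatorname{Re}(q\dot x/A)=-\sin\beta$;
2. the preimage under $\xi$ of the polygon $\xi(x_1)\to i\delta\to\delta$, on which $\operatorname{Re}\xi$ strictly increases;
3. the real axis, towards $0$.

Thus (7) holds with a fixed $c$. On the path, $q$ and $q'$ are bounded and $\mathcal R_0=O(N)$. So for each small $\varepsilon$, Lemma 5 gives a constant $y_\varepsilon$ such that, for large $m$,
$$|W/(Nq)+1|<\varepsilon\quad\text{along }\gamma\text{, down to }x=y_\varepsilon N^{-1/2}.\tag{15}$$

### Step 3: the round-trip factor

Put $y=\sqrt N x$. By (14), the equation for $v$ converges locally uniformly to
$$U''=(y^2+2j+1-2z)U.\tag{16}$$
Divide $v$ by the length of its Cauchy data $(v,\partial_yv)(0)$. Along any sequence $m\to\infty$ with convergent $z$, a subsequence then converges in $C^1_{\rm loc}$ to a nonzero solution of (16). By (15), the limit satisfies $|U'+yU|\le\frac12y|U|$ for large $y$, so it decays.

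Hence the Cauchy data of $v$ converge projectively, uniformly in $z$, to those of the parabolic cylinder function $U=D_{z-j-1}(\sqrt2\,y)$. At $z=z_0$ this is a multiple of the $n$-th Hermite function.

Since $\lambda=\omega^2+O(N)$ and $\sigma=O(N)$, we have
$$G=\omega^4(1+o(1)),\qquad B=O(N^3),\qquad T=O(N^4).$$
In Lemma 6 choose the holomorphic root $s=\omega^4(1+o(1))$. Then $(X,Y/\sqrt N)$ is obtained from $(v,\partial_yv)(0)$ by a matrix tending to the identity. Therefore, uniformly on a small disc,
$$\rho_m:=(-1)^n\frac{X+iY/\sqrt N}{X-iY/\sqrt N}\ \longrightarrow\ (-1)^n\frac{U(0)+iU'(0)}{U(0)-iU'(0)}=:e^{i\psi(z)} .$$
By the parity of Hermite functions we may take $\psi(z_0)=0$. The identity $(U\partial_zU'-U'\partial_zU)'=-2U^2$ gives
$$\psi'(z_0)=\frac{4\int_0^\infty U^2\,dy}{U(0)^2+U'(0)^2}>0 .$$

Lemma 4 now gives points $z_m\to z_0$ at which $XY=0$. By (9), $(v\tilde v)'(0)=0$ there, and by (13), $\tilde v\not\equiv0$. So $v_+=v$ and a multiple $v_-$ of $\tilde v$ satisfy (4). This is the required mode.

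### Step 4: the sign of $\operatorname{Im}\omega$

For real $z$, equations (10) and (13) give
$$\operatorname{Im}(\bar XY)=\frac{2k(x_+)}{G+s}\Big(\frac{\lambda}{2k(x_+)}\Big)^4(1+o(1)).$$
This has size comparable to $N$ and has the sign of $r_+^2-a$. Moreover,
$$|\rho_m|^2-1=-\frac{4\operatorname{Im}(\bar XY)}{\sqrt N\,|X-iY/\sqrt N|^2}.\tag{17}$$
By Lemma 4, $\operatorname{Im}\omega$ has the sign of $a-r_+^2$.

### Step 5: the size of $\operatorname{Im}\omega$

Let $z$ be real. The function $\varphi=f'/f=(W-ik)/A$ satisfies
$$A\varphi'=(A'-2ik)\varphi-A\varphi^2+O(N^2).$$
Near $x_+$ we have $-2ik=2Nq+O(N|x-x_+|+1)$. By (7), the derivative of $|\varphi|$ along $\gamma$ is there at most
$$|\dot\gamma/A|\,\big(-c'N|\varphi|+|A||\varphi|^2+CN^2\big).$$
This is negative at $|\varphi|=C_1N$ if $C_1$ is large and $|A|$ is small. Since $\varphi(x_+)=O(N)$, we get $|\varphi|\le C_1N$ on a fixed initial arc of $\gamma$. An initial arc of small length $\delta'$ thus contributes $O(\delta'N)$ to $\log f$.

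On the rest of $\gamma$ use (15). With $k_\infty=(1-ax^2)/(1+a)$, we obtain
$$N^{-1}\log|f(y_\varepsilon N^{-1/2})|=-\operatorname{Re}\int_{x_+}^0\frac{q+ik_\infty}{A}\,dx+O(\delta')+O_{\delta'}(\varepsilon)+o(1).$$
The integrand is holomorphic at $x_+$. Deforming the path to the real axis shows that the main term equals $I$.

On the real axis $|v|=|f|$. By (15) and Step 3, $|v(y_\varepsilon N^{-1/2})|$ is comparable to $|X-iY/\sqrt N|$ for fixed $\varepsilon$. Let $m\to\infty$, then $\varepsilon\to0$, then $\delta'\to0$. This gives
$$|X-iY/\sqrt N|=e^{NI+o(N)}$$
uniformly in real $z$. Together with (17) and Lemma 4, this proves (1).

## 5. The metric perturbation

Put $\zeta_\pm=r\pm ip$ and
$$D_\pm=\partial_r\mp\frac{(r^2+a^2)\partial_t+\Xi a\partial_\phi}{\Delta},\qquad Z=\partial_p-i\,\frac{(a^2-p^2)\partial_t+\Xi a\partial_\phi}{Q}.$$
These vector fields are null. The field $Z$ commutes with $D_\pm$ and is orthogonal to them. With $\vartheta=dt-a\Xi^{-1}\sin^2\theta\,d\phi$, the dual one-forms are
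$$D_\pm^\flat=\frac\Sigma\Delta dr\pm\vartheta,\qquad Z^\flat=\frac\Sigma Qdp+i\Big(dt-\frac{r^2+a^2}{\Xi a}d\phi\Big).$$

Let $\Phi_\pm=e^{-i\omega t+im\phi}r^3v_\pm\,QS(p)$, where $S$ and $v_\pm$ solve (2) and (3). Result (B) states that the following symmetric tensors solve the linearised Einstein equations:
$$\begin{aligned}h_\pm=\zeta_\mp^{-2}\Big\{&\Big[\Big(Z\mp\frac{2i}{\zeta_\pm}\Big)Z\Phi_\pm\Big](D_\pm^\flat)^2+\Big[\Big(D_\pm-\frac2{\zeta_\pm}\Big)D_\pm\Phi_\pm\Big](Z^\flat)^2\\&-2\Big[\Big(D_\pm Z-\frac{2p}\Sigma D_\pm-\frac{2r}\Sigma Z\Big)\Phi_\pm\Big]D_\pm^\flat Z^\flat\Big\}.\end{aligned}\tag{18}$$

To compare with [13], put $d=\sqrt{Q/2}$. Then $-h_-$ is the complex part of [13, (2.27)] in the tetrad $\mathbf l=D_-$, $\mathbf m=(d/\zeta_+)Z$, with potential $\Phi_-/d^2$. The relevant spin coefficients are
$$\epsilon=0,\quad \rho=-1/\zeta_-,\quad \tau=id/\Sigma,\quad \bar\pi=id/\zeta_+^2,\quad \beta=d'/(2\zeta_+),\quad \bar\alpha=\bar\pi-\beta .$$
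The formula for $h_+$ follows by applying the isometry $(t,\phi)\mapsto(-t,-\phi)$ and complex conjugation.

We take $h=h_++h_-$, built from the mode of §4.

**Smoothness.** In ingoing coordinates, $D_+$, $\Delta D_-$, $Z$, $\Phi_+$ and $\Delta^{-2}\Phi_-$ are smooth at the future horizon, away from the axis. Each factor $D_-$ or $D_-^\flat$ costs one power of $\Delta$, and each term of $h_-$ has at most two such factors. So $h$ is smooth there.

Near the axis $p=\pm a$, put $w=\sin\theta\,e^{\pm i\phi}$, using the ingoing azimuth. Then $wZ$ and $Z(w)/w$ are smooth. For $m\ge2$, both potentials are $w^2$ times smooth functions. The same count, with $Z$ in place of $D_-$, gives smoothness on the axis.

**Boundary condition.** Write $\Phi_\pm=r^3\Phi_\pm^0+r^2\Phi^1_\pm+O(r)$ and $\varpi=dp/Q-i\,d\phi/(\Xi a)$. In the square bracket multiplying $(Z^\flat)^2$, the terms of order $r$ cancel. Hence $x^2h_\pm$ is smooth at $x=0$, where it equals
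$$2(Z\Phi^0_\pm)(dx\mp\vartheta)\varpi-\big[2\Phi_\pm^1\pm(2\partial_t-6ip)\Phi_\pm^0\big]\varpi^2 .$$
Condition (4) says that $\Phi_+^0=\Phi_-^0$ and $\Phi_+^1=-\Phi_-^1$. Thus $x^2h=4(Z\Phi_+^0)\,dx\,\varpi$ at $x=0$, and the pullback to the boundary vanishes.

**The solution is not pure gauge.** Write $D=D_-$. The Koszul formula gives
$$\nabla_DD=\nabla_ZZ=0,\qquad \nabla_DZ=\nabla_ZD=(Z+iD)/\zeta_+ .$$
By (18), $h(Z,Z)=h(D,Z)=0$ and
$$h(D,D)=4\Delta^{-2}(\zeta_+^2Z^2-2i\zeta_+Z)\Phi_+ .$$
Suppose $h=\mathcal L_Vg$, and set $V_Z=g(V,Z)$ and $V_D=g(V,D)$. Then
$$ZV_Z=0,\qquad \zeta_+(DV_Z+ZV_D)=2V_Z+2iV_D,\qquad h(D,D)=2DV_D .$$
Applying $Z^2$ to the second equation gives $Z^3V_D=0$. Hence
$$0=Z^3h(D,D)=4\Delta^{-2}\zeta_+(\zeta_+Z+4i)Z^4\Phi_+ .$$
Since $\Phi_+$ is separated and $\zeta_+=r+ip$, this forces $Z^4\Phi_+=0$.

On our modes $Z$ acts as $\partial_p+H/Q$. So $QS\exp\int H/Q$ is a polynomial of degree at most three. But it vanishes to order $m+2$ at $p=-a$, a contradiction.

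Finally, if $\operatorname{Re}h$ were pure gauge, then so would be $\operatorname{Im}h=-m^{-1}\mathcal L_{\partial_\phi}\operatorname{Re}h$, and hence $h$. This proves Theorem 2. $\square$

## 6. Proof of Theorem 3

For $\Psi=e^{-i\omega t+im\phi}xv(x)S(p)$ the equations are
$$-(QS')'+\Big[\frac{H^2}Q-\Big(\frac94-\kappa^2\Big)p^2\Big]S=\lambda S,$$
$$(Av')'+\Big[\frac{k^2}A+\frac{1/4-\kappa^2}{x^2}+\frac J3-\lambda\Big]v=0 .$$
Take $z_0=j+2n+\frac32+\kappa$. Step 1 is unchanged. Let $v=Ef$ be the regular solution with $f(x_+)=1$. The Riccati equation holds with $\mathcal R_1=0$, and $\mathcal R_0=O(N)$ for $|x|\ge N^{-1/2}$. So (15) holds. The limit equation (16) acquires the extra term $(\kappa^2-\frac14)y^{-2}U$.

Let $\chi=y^{1/2+\kappa}(1+O(y^2))$ be the Frobenius solution at the boundary. The denominators $l(l+2\kappa)$, $l\ge2$, of its recursion do not vanish. So $\chi$ is holomorphic in $z$, is real for real $z$, and converges as $m\to\infty$. At $z_0$ its limit is a multiple $\chi_\infty$ of the decaying Laguerre function $y^{1/2+\kappa}e^{-y^2/2}L_n^{(\kappa)}(y^2)$.

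At a fixed point $y_0>0$ with $\chi_\infty(y_0)\ne0$, put
$$X=v/\chi,\qquad Y=A(\chi\,\partial_yv-v\,\partial_y\chi),\qquad\rho_m=\frac{X+iY}{X-iY}.$$
The boundary condition is $\rho_m=1$. As in Step 3, $\rho_m\to e^{i\psi}$ with $\psi(z_0)=0$. The same Wronskian identity, integrated over $(0,y_0)$ and $(y_0,\infty)$, gives $\psi'(z_0)=4\int_0^\infty\chi_\infty^2>0$.

For real $z$, the quantity $A\operatorname{Im}(\bar vv')$ is constant. Hence $\operatorname{Im}(\bar XY)=N^{-1/2}k(x_+)$. The argument of Step 5 gives $|X-iY|=e^{NI+o(N)}$. Lemma 4 completes the proof. $\square$

## 7. Mode stability when $a\le r_+^2$

Fix $m$, $r_+$ and $a_1<1$ with $a_1\le r_+^2$. Let $a$ vary in $[0,a_1]$, with $M$ determined by $\Delta(r_+)=0$. All these spacetimes are subextremal, since $r_+\Delta'(r_+)=3r_+^4+br_+^2-a^2>0$.

### 7.1 The mode determinant

Let $\operatorname{Im}\omega\ge0$. The Taylor recursions for (5) and (6) at $x_+$ have denominators $(l-1)A'+2ik$ and $(l+3)A'+2ik$, for $l\ge0$. Since $A'<0$ and $\operatorname{Re}(ik)\le0$ at $x_+$, only the first two denominators for (5) can vanish.

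Normalise the regular solutions by $u(x_+)=1$ and $f(x_+)=2ik(2ik-A')|_{x_+}$. This removes the poles, so
$$F(\omega,\lambda;a)=(v_+v_-)'(0)$$
is holomorphic in $(\omega,\lambda)$ and continuous in $a$.

Either $v_+$ spans the regular solutions of its equation, or $v_+\equiv0$ and all solutions of that equation are regular. In both cases, (3)–(4) has a nonzero regular solution exactly when $F=0$.

### 7.2 Stationary modes

**Lemma 7.** *If $\omega=m\omega_+$, every eigenvalue of $\mathsf L$ satisfies $\lambda\ge\omega^2-6a$. If moreover $\omega=0$, then $\lambda\ge2$.*

*Proof.* For $a=0$ the eigenvalues are $(\ell-1)(\ell+2)\ge4$. For $m=0$ the potential is $4\Xi^2p^2/Q+2+2(a^2-p^2)\ge2$. By the symmetry $(m,\omega,p)\mapsto-(m,\omega,p)$, we may now assume $a>0$ and $m\ge1$.

The Hawking–Reall bound says that $0\le m\omega_+\le\mu=(1-a)m$. Since $\mathsf L_2<1$, the bottom of the spectrum of $\mathsf L-\omega^2$ is concave in $\omega$. It therefore suffices to prove $\mathsf L\ge\omega^2-6a$ at $\omega=0$ and at $\omega=\mu$.

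We use Barta's inequality: $\mathsf L\ge\inf(\mathsf LS/S)$ for any smooth $S>0$ on $(-a,a)$. Put $\mathcal B\chi=Q\chi''-Q'\chi'+6p^2\chi$, so that
$$\mathcal B1=6p^2,\quad\mathcal Bp=2bp+2p^3,\quad\mathcal Bp^2=2a^2+2bp^2,\quad\mathcal Bp^3=6a^2p .$$
For $S=Q^{-1}\chi\exp(-\int\tilde H/Q)$ one has
$$-\frac{\mathsf LS}S=\frac{\mathcal B\chi-2\tilde H\chi'}\chi+\frac{\tilde H^2-H^2+2(\tilde H-H)Q'}Q+8\omega p-\tilde H' .$$

At $\omega=0$, take $\tilde H=H=\Xi am$ and $\chi=(a+p)^3$. Then
$$-\frac{\mathsf LS}S=\frac{6a(1+ap-\Xi m)}{a+p}\le6a^2\le 6a .$$

At $\omega=\mu$, take $\tilde H=Np$ with $N=\Xi m$, and $\chi=(a+p)^2l(p)$. Then
$$\mu^2-\frac{\mathsf LS}S=\frac{\mathcal B\chi}\chi+N\Big(\frac{3p-1}{1+p}-\frac{2pl'}l\Big).$$
For $m\ge2$ choose $l=1+p$. The right side becomes
$$6a+(1-a)\,\frac{2(1-ap)-m(1+a)(1-p)}{1+p}.$$
This is at most $6a$, because $(1+a)(1-p)\ge1-ap$. For $m=1$ choose $l=a-p$. The right side becomes $-2+\Xi(3p-1)/(1+p)$, which is negative. $\square$

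**Lemma 8.** *Let $\omega=m\omega_+$, and let $\lambda\in\mathbb R$ satisfy the inequalities of Lemma 7. Then $F\ne0$.*

*Proof.* We first reduce to a condition on $(|v_-|^2)'(0)$, as in [2, 3]. In the variable $r$, the function $\mathsf f=r^3f$ solves
$$\Delta\mathsf f''-\big(\Delta'+2i\omega(r^2-r_+^2)\big)\mathsf f'+(6r^2+6i\omega r-\lambda)\mathsf f=0 .$$
For a smooth solution, evaluate this equation and its derivative at $r_+$. This gives $\mathcal O\,\mathsf f(r_+)=0$, where
$$\mathcal O=\lambda(\lambda+2b)-12a^2-12\omega^2r_+^2-4i\omega(2r_+\lambda+3M).$$
If $\omega=0$, then $\lambda\ge2$, so $\mathcal O>0$. If $\omega\ne0$ and $\operatorname{Im}\mathcal O=0$, then $-6a\le\lambda<0$. Since $b\ge 2a$, this gives $\lambda(\lambda+2b)\le12a^2$, so $\operatorname{Re}\mathcal O<0$.

Thus $\mathcal O\ne0$, and every smooth $f$ vanishes to second order at $x_+$. It follows that $v_+$ is a nonzero multiple of $\bar v_-$. It remains to show that $(|v|^2)'(0)\ne0$ for $v=v_-$.

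Put $w=x/x_+$ and $v_0=(1-w)^2(1+2w)$. Using $A(x_+)=0$, direct expansion gives, for $0<w<1$,
$$-\frac{Av_0''-A'v_0'+Jv_0}{v_0}=\frac{6r_+^2+6Mw/r_+}{1+2w}>6a .$$
The inequality holds because $r_+^2\ge a$ and $2M/r_+=r_+^2+b+a^2/r_+^2>4a$. Also $k=\omega(1-w^2)$, and
$$A-(1-w^2)^2=w^2(1-w)\big[2+bx_+^2+(1-a^2x_+^4)w\big]\ge0 .$$
So $k^2/A\le\omega^2$.

Multiply (3) by $\bar v/A^2$, integrate, and take real parts. Then substitute $v=v_0\cdot(v/v_0)$. No further boundary terms appear, since $v=O(A^2)$ and $v_0'(0)=0$. We obtain
$$\begin{aligned}-\tfrac12(|v|^2)'(0)&=\int_0^{x_+}\Big[\frac{|v'|^2}A+\Big(\lambda-J-\frac{k^2}A\Big)\frac{|v|^2}{A^2}\Big]dx\\&>\int_0^{x_+}\Big[\frac{v_0^2}A\,|(v/v_0)'|^2+(\lambda-\omega^2+6a)\frac{|v|^2}{A^2}\Big]dx\ \ge0 .\qquad\square\end{aligned}$$

By (A) and Lemmas 7 and 8, there are no real modes when $a\le r_+^2$.

### 7.3 An a priori bound

To deform to $a=0$, we must show that growing modes cannot escape to infinity. Fix $\delta>0$ with $\delta(1+x_+^2)<1-a_1^2$.

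**Lemma 9.**

*(i) There is a constant $C_0$ such that $F\ne0$ whenever $\omega$ is real and $\lambda\ge C_0(1+a|\omega|)$.*

*(ii) Suppose $a_\nu\to a$, $\operatorname{Im}\omega_\nu\ge0$, $|\omega_\nu|\to\infty$ and $\lambda_\nu/\omega_\nu^2\to L\in[0,a^2+\delta]$. Then $F(\omega_\nu,\lambda_\nu;a_\nu)\ne0$ for large $\nu$.*

*Proof.* (i) If $\omega=m\omega_+$, use Lemma 8. Otherwise $f(x_+)\ne0$. We have $|\sigma|\le a|\omega|+|m|$ and $|\omega\sigma|\le(a|\omega|+|m|)^2$. So (8) gives $\mathcal K>0$ for large $C_0$. Choose a real root $s$ with $G+s\ne0$.

The linear map (11) has determinant $\mathcal K+144M^2\omega^2>0$. Thus $f''''$ is a nonzero multiple of $u$, and $f''''(x_+)\ne0$. By (10), $XY\ne0$. By (9), $F\ne0$.

(ii) Pass to a subsequence with $\omega_\nu/|\omega_\nu|\to e^{i\theta_0}$, where $\theta_0\in[0,\pi]$. Since $A\le(1+a^2x^2)(1+x^2)$, the choice of $\delta$ makes
$$\chi=\big((1+a^2x^2)^2-LA\big)^{1/2}$$
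positive on $[0,x_+]$. Put $N=|\omega_\nu|$ and $q=-ie^{i\theta_0}\chi$.

Both functions $W_\pm=Av_\pm'/v_\pm$ satisfy the equation of Lemma 5 with $\mathcal R_1=O(1)$ and $\mathcal R_0=o(N^2)$. Also $W_\pm(x_+)=-Nq(x_+)+o(N)$.

Choose a small $\beta$ with $\sin(\theta_0+\beta)>0$. The backward orbit of $0$ under $\dot x=-e^{i\beta}A/\chi$ tends to the source $x_+$ and satisfies (7). It still satisfies (7) for the parameters $a_\nu$, because $A_\nu/A\to1$ uniformly near $[0,x_+]$.

Lemma 5 gives $|W_\pm(0)/(Nq(0))+1|<\frac12$. Hence $F=v_+v_-(W_++W_-)|_{x=0}\ne0$. $\square$

**Lemma 10.** *The pairs $(\omega,\lambda)$ of separated modes with $\operatorname{Im}\omega>0$ and $a\in[0,a_1]$ form a bounded set.*

*Proof.* Pairing (2) with the normalised eigenfunction gives
$$\lambda=L_0+L_1\omega+L_2\omega^2,$$
with real coefficients satisfying $L_0\ge-C$, $|L_1|\le C$ and $0\le L_2\le a^2$.

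Suppose there is an unbounded sequence of modes. Lemma 9(ii) excludes any subsequence with $|\omega|\to\infty$ and $L_0/|\omega|^2\to0$. So, along a subsequence, $L_0\to\infty$ and $L_0\ge\varepsilon|\omega|^2$ for a fixed $\varepsilon>0$.

Take a member $(\omega_*,\lambda_*,a_*)$ of this subsequence, and define the real quadratic polynomial
$$\Lambda(\omega)=L_0+L_1\omega+L_2\omega^2+\delta(\omega-\omega_*)(\omega-\bar\omega_*).$$
Then $\Lambda(\omega_*)=\lambda_*$. For real $\omega$ we have $\omega^2\le2|\omega-\omega_*|^2+2L_0/\varepsilon$. Hence, with $c>0$ depending only on $\varepsilon$ and $\delta$,
$$\Lambda(\omega)\ge\tfrac12L_0+c\,\omega^2-C|\omega|\ge C_0(1+|\omega|),$$
provided the member was chosen with $L_0$ large enough.

For $0\le\tau\le1$, consider the function $\omega\mapsto F(\omega,\Lambda(\tau\omega);\tau a_*)$. By Lemma 9(i) it has no real zeros. By Lemma 9(ii) its zeros in the upper half plane are bounded uniformly in $\tau$. So their number does not depend on $\tau$. This number is positive, since $\omega_*$ is a zero for $\tau=1$.

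At $\tau=0$ we have $a=0$ and a constant separation parameter $\Lambda(0)\ge C_0$. Increase this constant to an eigenvalue $(\ell-1)(\ell+2)$ of $\mathsf L$. By Lemma 9 the number of zeros is again unchanged. This produces a growing mode for $a=0$, contradicting (A). $\square$

### 7.4 Proof of Theorem 1

If $a>r_+^2$, Theorem 2 gives growing modes.

For the converse, let $\mathcal W(\omega,\lambda;a)$ be the Wronskian of the two Frobenius solutions of (2) that are regular at the two poles, normalised in the variable $\cos\theta$. It is entire in $(\omega,\lambda)$ and continuous in $a$. Separated modes correspond exactly to zeros of the map $(F,\mathcal W)$.

By §7.2 and Lemma 10, the zeros with $\operatorname{Im}\omega\ge0$ and $a\in[0,a_1]$ lie in a fixed compact subset of $\{\operatorname{Im}\omega>0\}\times\mathbb C$. The Brouwer degree of $(F,\mathcal W)$ on a neighbourhood of this subset is therefore independent of $a$. By (A), it is zero at $a=0$.

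A compact analytic subset of a domain in $\mathbb C^2$ is finite, and an isolated zero of a holomorphic map has positive index. So there are no zeros for any $a\in[0,a_1]$. Since $m$ and $a_1$ were arbitrary, mode stability holds whenever $a\le r_+^2$. $\square$
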